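\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,esint,enumitem}
\usepackage[left=3.25cm,right=3.25cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}
\setenumerate{label={\rm(\alph*)}}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\rsym}{\mathbb{R}^{n\times n}_{\mathrm{sym}}}
\newcommand{\sg}{\varepsilon}
\newcommand{\E}{\mathrm{E}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\lebe}{\mathrm{L}}
\newcommand{\sobo}{\mathrm{W}}
\newcommand{\hold}{\mathrm{C}}
\newcommand{\bv}{\mathrm{BV}}
\newcommand{\bd}{\mathrm{BD}}
\newcommand{\ld}{\mathrm{LD}}
\newcommand{\gm}{\mathrm{GM}}
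\newcommand{\locc}{\mathrm{loc}}
\newcommand{\Leb}{\mathscr{L}}
\newcommand{\Haus}{\mathscr{H}}
\newcommand{\cont}{\mathscr{H}^{n-1}_{\infty}}
\newcommand{\Rig}{\mathscr{R}}
\newcommand{\Max}{\mathcal{M}}
\newcommand{\Nax}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[The sharp ellipticity range on BD]{Unconditional Sobolev regularity on $\bd$\\ in the sharp ellipticity range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the ellipticity range in which all generalised minima of convex linear growth functionals on $\bd$ are Sobolev maps. If the integrand is $a$-elliptic with $1<a\leq 3$, then every generalised minimiser belongs to $\sobo^{1,1}_{\locc}$, and to $\sobo^{1,p}_{\locc}$ for some $p>1$ if $a<3$. This holds in every dimension $n\geq2$. It was previously known for $a<1+\frac2n$, or for minima that are assumed to be locally bounded. For every $a>3$ and $n\geq 2$ we exhibit a minimiser with an interior jump. The regularity theorem also removes the boundedness hypothesis from the vectorial full gradient theory on $\bv$. The case $a=3$ rests on a Korn-type inequality in $\lebe^{1}$ involving a two-sided maximal function along lines.
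\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Convex energies that grow linearly in the symmetric gradient $\sg(u)=\frac12(\D u+\D u^{\top})$, as in plasticity \cite{Temam}, attain their infima only after relaxation to the space $\bd$ of functions of bounded deformation. A minimiser may then fail to be a Sobolev map for two reasons. Its symmetric gradient is a measure $\E u$ and may have a singular part. If it has none, the full gradient may still fail to be integrable, because Korn's inequality is false in $\lebe^{1}$ by a theorem of \textsc{Ornstein} \cite{Ornstein}. In this paper we find out how far the ellipticity of the integrand may degenerate before Sobolev regularity is lost.

\subsection{Aim and scope}
Let $n\geq 2$ and let $\Omega\subset\R^{n}$ be a bounded open set with Lipschitz boundary. We study $F[v]=\int_{\Omega}f(\sg(v))\dif x$ for integrands $f\in\hold^{2}(\rsym)$ of \emph{linear growth},
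\begin{equation}\label{eq:LG}\tag{LG}
c_{1}|z|-\gamma\leq f(z)\leq c_{2}(1+|z|)\qquad\text{for all }z\in\rsym,
\end{equation}
which are \emph{$a$-elliptic} for some $a>1$:
\begin{equation}\label{eq:ell}
\lambda\frac{|\xi|^{2}}{(1+|z|^{2})^{a/2}}\leq\langle f''(z)\xi,\xi\rangle\leq\Lambda\frac{|\xi|^{2}}{(1+|z|^{2})^{1/2}}\qquad\text{for all }z,\xi\in\rsym.
\end{equation}
Here $c_1,c_2,\gamma,\lambda,\Lambda$ are positive constants. The exponent $a$ is often called $\mu$ in the literature. The area-type integrand $\sqrt{1+|z|^{2}}$ has $a=3$.

For $u\in\bd(\Omega)$ we split $\E u=\mathscr{E}u\,\Leb^{n}+\E^{s}u$ into its absolutely continuous and singular parts. With the recession function $f^{\infty}(z)=\lim_{t\searrow0}tf(z/t)$, put
\[
\int_{\omega}f(\E u):=\int_{\omega}f(\mathscr{E}u)\dif x+\int_{\omega}f^{\infty}\Big(\frac{\mathrm{d}\E^{s}u}{\mathrm{d}|\E^{s}u|}\Big)\dif|\E^{s}u|.
\]
The maps with $\E^{s}u=0$ form the space $\ld(\Omega)$. Given $u_{0}\in\ld(\Omega)$, the set $\gm(F;u_{0})$ of \emph{generalised minima} consists of the minimisers over $\bd(\Omega)$ of
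\begin{equation}\label{eq:relaxed}
\overline{F}_{u_{0}}[u]:=\int_{\Omega}f(\E u)+\int_{\partial\Omega}f^{\infty}\big((u_{0}-u)\odot\nu_{\partial\Omega}\big)\dif\Haus^{n-1}.
\end{equation}
We write $u\in\gm_{\locc}(F)$ if $u\in\bd_{\locc}(\Omega)$ and $\int_{\omega}f(\E u)\leq\int_{\omega}f(\E(u+\varphi))$ whenever $\omega\Subset\Omega$ is open and $\varphi\in\bd(\Omega)$ has compact support in $\omega$. By gluing and subadditivity of $f^{\infty}$, this is the same as being a generalised minimiser for one's own trace on every Lipschitz set $\omega\Subset\Omega$. Clearly $\gm(F;u_{0})\subset\gm_{\locc}(F)$. Since generalised minima need not be unique, we aim for statements about all of them.

\subsection{$\sobo^{1,1}_{\locc}$-regularity of minima}
The known results fall into two groups. Without further hypotheses, \textsc{Gmeineder \& Kristensen} \cite{GK} obtained $\sobo^{1,1}_{\locc}$-regularity for $a<1+\frac1n$, and \textsc{Gmeineder} \cite[Thm.~1.1]{Gm20} reached $a<1+\frac2n$; see \textsc{Eitler \& Lewintan} \cite{EL} for other operators in the plane. For minima that are \emph{assumed to be locally bounded}, \textsc{Beck, Eitler \& Gmeineder} \cite{BEG} covered $a\leq3$. However, as pointed out in \cite{Gm20,BEG}, the maximum principles and truncations by which one would verify boundedness are unavailable for the symmetric gradient.

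The vectorial full gradient theory, due to \textsc{Bildhauer} \cite{Bi} and \textsc{Beck \& Schmidt} \cite{BS}, has the same two ranges. There, \textsc{Beck, Gmeineder \& Sch\"affner} \cite{BGS} recently added the case $a=n=2$ to the unconditional range, and left open whether $1+\frac2n$ can be raised even to $1+\frac{2}{n-1}$.

Our main result is that neither the dimensional restriction nor the boundedness hypothesis is needed.

\begin{theorem}[Unconditional $\sobo^{1,1}_{\locc}$-regularity]\label{thm:main}
Let $n\geq2$ and let $f\in\hold^{2}(\rsym)$ satisfy \eqref{eq:LG} and \eqref{eq:ell} with $1<a\leq3$. Then $\gm_{\locc}(F)\subset\sobo^{1,1}_{\locc}(\Omega;\R^{n})$. In particular,
\[
\gm(F;u_{0})\subset\ld(\Omega)\cap\sobo^{1,1}_{\locc}(\Omega;\R^{n})\qquad\text{for every }u_{0}\in\ld(\Omega).
\]
Moreover, there are $\kappa=\kappa(n,c_{1},c_{2},\gamma)>0$ and $C=C(n,a,c_{1},c_{2},\gamma,\lambda,\Lambda)$ with the following property. Let $u\in\gm_{\locc}(F)$, let $B=B(x_{0},r)$ satisfy $15B\Subset\Omega$, and put $m:=1+|\E u|(15B)/\Leb^{n}(15B)$.
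\begin{enumerate}
\item\label{it:sub} If $a<3$ and $p:=1+\kappa(3-a)$, then
\[
\Big(\fint_{B}|\nabla u|^{p}\dif x\Big)^{\frac1p}\leq C\Big(m^{\frac{1+2\kappa}{p}}+\frac1r\fint_{B}|u|\dif x\Big).
\]
\item\label{it:crit} If $a=3$, then $\fint_{B}|\sg(u)|\log^{2\kappa}(1+|\sg(u)|)\dif x\leq Cm^{1+2\kappa}$ and
\[
\fint_{B}|\nabla u|\dif x\leq C\Big(m\log(2+m)+\frac1r\fint_{B}|u|\dif x\Big).
\]
\end{enumerate}
\end{theorem}

The range of $a$ cannot be enlarged in any dimension.

\begin{theorem}[Sharpness]\label{thm:sharp}
For every $n\geq2$ and $a>3$ there are $f\in\hold^{\infty}(\rsym)$ with \eqref{eq:LG} and \eqref{eq:ell}, a datum $u_{0}\in\ld(\Omega)$ and a bounded $u\in\gm(F;u_{0})$ which jumps across a hyperplane inside $\Omega$. In particular, $u\notin\ld_{\locc}(\Omega)$.
\end{theorem}

For scalar full gradient problems in the plane, the failure of $\sobo^{1,1}$-regularity for $a>3$ is a recent theorem of \textsc{Gmeineder} \cite{Gm26}, and Theorem~\ref{thm:sharp} is its counterpart on $\bd$. In the other direction, Theorem~\ref{thm:main} contains the corresponding statement on $\bv$, which settles the question from \cite{BGS} mentioned above.

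\begin{corollary}[Full gradients]\label{cor:BV}
Let $N\geq1$ and let $H\in\hold^{2}(\R^{N\times n})$ satisfy \eqref{eq:LG} and \eqref{eq:ell} on $\R^{N\times n}$ with $1<a\leq3$. Then every local minimiser $v\in\bv_{\locc}(\Omega;\R^{N})$ of $\int H(\D v)$ belongs to $\sobo^{1,1}_{\locc}(\Omega;\R^{N})$. If $a<3$, it belongs to $\sobo^{1,p}_{\locc}(\Omega;\R^{N})$ for some $p>1$.
\end{corollary}

What is sharp here is the range of $a$. We make no such claim for the exponent $p$: the explicit exponents of \cite{Gm20} for $a<1+\frac2n$ and the $\lebe\log\lebe$-bound of \cite{BEG} for bounded minima are not superseded.

\subsection{A Korn-type inequality in $\lebe^{1}$}
For $a=3$, the logarithmic gain in Theorem~\ref{thm:main}\ref{it:crit} is too small for singular integral estimates, which need $\sg(u)\in\lebe\log\lebe$ in order to give $\nabla u\in\lebe^{1}$. We use a different criterion. For a Borel function $g\geq0$ on $\R^n$ and $(x,\xi)\in\R^{n}\times\Sph$, let
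\begin{equation}\label{eq:N}
\Nax g(x,\xi):=\sup_{r>0}\frac1r\min\Big\{\int_{0}^{r}g(x+t\xi)\dif t,\ \int_{0}^{r}g(x-t\xi)\dif t\Big\}.
\end{equation}

\begin{theorem}\label{thm:korn}
If $u\in\ld(\R^{n})$ has compact support, then its approximate gradient satisfies
\[
\int_{\R^{n}}|\nabla u|\dif x\leq c(n)\int_{\R^{n}}\int_{\Sph}\Nax|\sg(u)|(x,\xi)\dif\xi\dif x.
\]
\end{theorem}

With a maximum in place of the minimum in \eqref{eq:N}, this would be the classical $\lebe\log\lebe$-estimate. The minimum matters because a thin flat layer of large strain lies on only one side of a point outside it, and so produces no logarithm.

\subsection{Organisation of the paper}
Section~\ref{sec:prelims} collects the tools, among them the second order estimate of \cite{Gm20} from which we start. Theorem~\ref{thm:sharp} is proved in Section~\ref{sec:example}. In Section~\ref{sec:sub} we exclude singular parts and prove Theorem~\ref{thm:main}\ref{it:sub}. Section~\ref{sec:korn} contains the proof of Theorem~\ref{thm:korn}, which is applied to the case $a=3$ in Section~\ref{sec:crit}. Corollary~\ref{cor:BV} and uniqueness are treated in Section~\ref{sec:ext}.

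\section{Preliminaries}\label{sec:prelims}
\subsection{General notation}
Balls are open, $B_{r}:=B(0,r)$, and $kB$ is the ball concentric with $B$ and of $k$ times its radius. Matrices carry the Frobenius norm, and $b\odot b'$ is the symmetric part of $b\otimes b'$. The measure $\mathrm{d}\xi$ on $\Sph$ is the rotation invariant probability measure. We write $|A|$ for the Lebesgue measure of a set, and also for the measure $\mathrm{d}x\dif\xi$ of a subset of $\R^{n}\times\Sph$. The centred Hardy--Littlewood maximal operator is $\Max$. The Hausdorff content is normalised as
\[
\cont(A):=\inf\Big\{\sum_{i}r_{i}^{n-1}\colon A\subset\bigcup_{i}B(x_{i},r_{i})\Big\}.
\]
By Vitali's lemma we mean the $5r$-covering lemma. Constants $c$ depend on $n$ only, while constants $C$ may also depend on $a,c_{1},c_{2},\gamma,\lambda,\Lambda$.

\subsection{Function spaces}
Let $\Rig$ be the space of rigid deformations $x\mapsto Wx+b$ with $W$ skew-symmetric, and let $B$ be a ball of radius $r$. By equivalence of norms,
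\begin{equation}\label{eq:rigid}
\sup_{B}|\pi|+r|\nabla\pi|\leq c\fint_{B}|\pi|\dif x\qquad\text{for }\pi\in\Rig.
\end{equation}
For $u\in\ld(B)$, the Sobolev--Poincar\'e inequality \cite{Temam} provides $\pi\in\Rig$ with
\begin{equation}\label{eq:SP}
\|u-\pi\|_{\lebe^{n/(n-1)}(B)}\leq c\|\sg(u)\|_{\lebe^{1}(B)}.
\end{equation}
By \textsc{Ambrosio, Coscia \& Dal Maso} \cite[Thms.~4.3, 7.4]{ACD}, every $u\in\bd(B)$ is approximately differentiable almost everywhere, the symmetric part of its approximate gradient $\nabla u$ is $\mathscr{E}u$, and
\begin{equation}\label{eq:weak}
|\{x\in B\colon|\nabla u(x)|>t\}|\leq\frac{c(n,r)}{t}\big(\|u\|_{\lebe^{1}(B)}+|\E u|(B)\big)\qquad\text{for }t>0.
\end{equation}
We also need the following form of \textsc{Gustin}'s boxing inequality \cite{Gustin}.

\begin{lemma}\label{lem:box}
Let $g\in\bv(\R^{n})$ and $t>0$. After removal of a Lebesgue null set, $\{g>t\}$ has content $\cont$ at most $c|\D g|(\R^{n})/t$.
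\end{lemma}
\begin{proof}
By the coarea formula, some set $A=\{g>s\}$ with $\frac t2<s<t$ has perimeter at most $2|\D g|(\R^{n})/t$. Since $|A|<\infty$, each density point of $A$ is the centre of a ball which $A$ fills exactly by half. If $\rho$ is its radius, the perimeter of $A$ in this ball is at least $\rho^{n-1}/c$ by the relative isoperimetric inequality. Now apply Vitali's lemma.
\end{proof}

\subsection{Estimates along segments}
Let $B$ be a ball of radius $r$. For Borel functions $g\geq0$,
\begin{equation}\label{eq:segment}
\fint_{B}\fint_{B}\int_{[x,y]}g\dif\Haus^{1}\dif x\dif y\leq cr^{1-n}\int_{B}g\dif x.
\end{equation}
Indeed, by symmetry it suffices to integrate over the points $y+t(x-y)$ with $\frac12\leq t\leq1$, and then to change variables in $x$. For $A\subset B$ we have
\begin{equation}\label{eq:hit}
|A|\leq cr\,\cont(A),\qquad\big|\{(x,y)\in B\times B\colon[x,y]\cap A\neq\emptyset\}\big|\leq cr^{n+1}\cont(A).
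\end{equation}
Both bounds follow from the fact that a cylinder of radius $\rho$ meets $B$ in volume at most $cr\rho^{n-1}$; for the second, use polar coordinates for $y-x$.

For a map $u$ with values in $\R^{n}$ we put
\[
d_{u}(x,y):=\langle u(x)-u(y),x-y\rangle .
\]
Then $d_{u-\pi}=d_{u}$ for $\pi\in\Rig$. If $u\in\ld(B)$, then
\begin{equation}\label{eq:slice}
|d_{u}(x,y)|\leq|x-y|\int_{[x,y]}|\sg(u)|\dif\Haus^{1}\qquad\text{for a.e. }(x,y)\in B\times B.
\end{equation}
This is clear for smooth maps, and extends by approximation and \eqref{eq:segment}. The next lemma is an elementary variant of the Korn--Poincar\'e inequality with exceptional sets of \textsc{Chambolle, Conti \& Francfort} \cite{CCF}.

\begin{lemma}\label{lem:KP}
Let $u\colon B\to\R^{n}$ be measurable and let $\tau,\delta>0$. Suppose that $|d_{u}|\leq\tau r$ on $B\times B$ outside a set of measure at most $\delta|B|^{2}$. Then there is $\pi\in\Rig$ such that $|u-\pi|\leq c\tau$ on $B$ outside a set of measure at most $c\delta|B|$.
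\end{lemma}
\begin{proof}
We may assume that $B=B_{1}$ and that $\delta$ is small in terms of $n$. Choose $z_{0},\dots,z_{n}$ independently and uniformly in the balls of radius $\frac{1}{10n}$ around $0,\frac12e_{1},\dots,\frac12e_{n}$. The probability that $|d_{u}(z_{i},z_{j})|>\tau$ for some $i,j$ is at most $c\delta$. The expected measure of $X:=\{x\in B\colon\max_{i}|d_{u}(x,z_{i})|>\tau\}$ is also at most $c\delta$. Hence we can fix the $z_{i}$ so that $|d_{u}(z_{i},z_{j})|\leq\tau$ for all $i,j$ and $|X|\leq c\delta$.

Write the affine map that agrees with $u$ at $z_{0},\dots,z_{n}$ as $\pi(x)+Sx$, with $\pi\in\Rig$ and $S$ symmetric. Then $|\langle S(z_{i}-z_{j}),z_{i}-z_{j}\rangle|\leq\tau$. The vectors $z_{i}-z_{0}$ form a uniformly non-degenerate basis, so polarisation gives $|S|\leq c\tau$. Thus $|(u-\pi)(z_{i})|\leq c\tau$. For $x\notin X$ it follows that $|\langle(u-\pi)(x),x-z_{i}\rangle|\leq c\tau$ for all $i$. Taking differences, $|\langle(u-\pi)(x),z_{i}-z_{0}\rangle|\leq c\tau$ for all $i$, and so $|(u-\pi)(x)|\leq c\tau$.
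\end{proof}

\subsection{Viscosity approximations}
Condition \eqref{eq:ell} enters the proof of Theorem~\ref{thm:main} only through the following known result.

\begin{proposition}[\textsc{Gmeineder} \cite{Gm20}]\label{prop:visc}
Let $f\in\hold^2(\rsym)$ satisfy \eqref{eq:LG} and \eqref{eq:ell} for some $a>1$. Let $u\in\gm_{\locc}(F)$ and let $B$ be a ball of radius $r$ with $5B\Subset\Omega$. Then there are $v_{j}\in\sobo^{2,2}_{\locc}(5B;\R^{n})$ with $v_{j}\to u$ in $\lebe^{1}(5B;\R^{n})$ and
\[
\limsup_{j\to\infty}\Big(\int_{5B}|\sg(v_{j})|\dif x+r^{2}\int_{B}\frac{|\nabla\sg(v_{j})|^{2}}{(1+|\sg(v_{j})|)^{a}}\dif x\Big)\leq C\big(r^{n}+|\E u|(5B)\big).
\]
\end{proposition}

Here $(v_{j})$ is the Ekeland sequence of \cite[Sec.~4.2]{Gm20} on $5B$. The statement combines Lemmas~4.1, 4.2 and Theorem~4.3 of that paper with the lower bound in \eqref{eq:ell}, as is done at the beginning of \cite[Sec.~4.5]{Gm20}. None of these results restricts $a$, and the normalisation $r<1$ made there is removed by scaling.

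\section{Limitations and the proof of Theorem~\ref{thm:sharp}}\label{sec:example}
Fix $a>3$. As in \cite{Gm26}, the jump will sit on a hyperplane. Minimality will be certified by a solenoidal stress field which reaches the boundary of $f'(\rsym)$ along this hyperplane. A stress field that degenerates along a line also underlies the non-Lipschitz minima of \textsc{De Filippis} \cite{DF}. In our setting the stress must be symmetric, which imposes a second equilibrium equation. The mixed terms in the following polynomials serve to satisfy it.

We use linear coordinates $z=(q,\zeta)$ on $\rsym$, where $q=2z_{12}$, $\zeta_{1}=z_{11}$, $\zeta_{2}=z_{22}$, and the other components of $\zeta$ are the $z_{ij}$ with $i\leq j$ and $j\geq3$. Put
\[
\Phi(\zeta):=1+\tfrac12|\zeta|^{2}+\tfrac13\zeta_{1}^{3}\zeta_{2},\qquad\Psi(\zeta):=\tfrac{1}{a-2}-\tfrac{a-5}{3}\zeta_{1}\zeta_{2}.
\]

\begin{lemma}\label{lem:integrand}
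There are $\delta,R>0$ and $f\in\hold^{\infty}(\rsym)$ with \eqref{eq:LG} and \eqref{eq:ell} such that
\begin{equation}\label{eq:cone}
f(z)=q\,\Phi(\zeta/q)+q^{2-a}\Psi(\zeta/q)\qquad\text{whenever }q>R\text{ and }|\zeta|<\delta q.
\end{equation}
\end{lemma}
\begin{proof}
We work with the Euclidean norm $\|z\|=(q^{2}+|\zeta|^{2})^{1/2}$, which only affects constants. Let $\chi_{0}$ be a smooth cut-off function with values in $[0,1]$, equal to $1$ for $|\zeta|\leq1$ and to $0$ for $|\zeta|\geq2$. For $z\neq0$ put $\chi(z)=\chi_{0}(\zeta/(\delta q))$ if $q>0$ and $\chi(z)=0$ otherwise, and let
\[
f_{1}:=\chi\, q\,\Phi(\zeta/q)+(1-\chi)\|z\|,\qquad f_{2}:=\chi\, q^{2-a}\Psi(\zeta/q)+(1-\chi)\|z\|^{2-a}.
\]
These functions are smooth away from $0$ and positively homogeneous of degrees $1$ and $2-a$. Since $\Phi(\zeta)-\sqrt{1+|\zeta|^{2}}$ vanishes to fourth order at $0$, the function $f_{1}-\|\cdot\|$ is $O(\delta^{2})$ in $\hold^{2}$ near the unit sphere. Split $\xi=tz/\|z\|+\xi'$ with $\xi'\perp z$, and recall that $f_{1}''(z)z=0$. For small $\delta$ we get
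\[
f_{1}(z)\geq\tfrac12\|z\|,\qquad\langle f_{1}''(z)\xi,\xi\rangle\geq\frac{\|\xi'\|^{2}}{2\|z\|},\qquad f_{2}(z)>0.
\]
By homogeneity, $\langle f_{2}''(z)z,z\rangle=(a-1)(a-2)f_{2}(z)$. Young's inequality therefore gives $\langle f_{2}''(z)\xi,\xi\rangle\geq\|z\|^{-a}(t^{2}/C-C\|\xi'\|^{2})$. Hence $g:=f_{1}+f_{2}$ satisfies \eqref{eq:ell} for $\|z\|\geq R_{0}$ if $R_{0}$ is large.

It remains to modify $g$ on a bounded set. Let $L>\max_{\|z\|=R_{0}}g$. Let $\psi$ be smooth, convex and non-decreasing, constant on $(-\infty,L]$, and such that $\psi(t)=t$ for large $t$. Define $\widetilde g=\psi\circ g$ for $\|z\|\geq R_{0}$ and $\widetilde g=\psi(L)$ otherwise. Then $\widetilde g$ is smooth and convex, and it equals $g$ for $\|z\|\geq R_{1}$ with some $R_{1}>R_{0}$. To obtain $f$, add to $\widetilde g$ a small positive multiple of a function in $\hold_{c}^{\infty}$ that equals $\|z\|^{2}$ for $\|z\|\leq R_{1}$.
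\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $f$ be as in Lemma~\ref{lem:integrand}. By translation and the scaling $u\mapsto r^{-1}u(r\,\cdot)$, we may assume that $\Omega$ contains $0$ and is as small as we wish.

\emph{Step 1. The displacement.} Let $\ell$ be the local solution of $\ell''=-2\ell^{a-2}$ with $\ell(0)=1$ and $\ell'(0)=0$. The functions $\alpha:=-\ell'/\ell$ and $\beta:=\ell^{a-3}$ satisfy
\begin{equation}\label{eq:ode}
\alpha'=\alpha^{2}+2\beta,\qquad\beta'=-(a-3)\alpha\beta.
\end{equation}
Since $a>3$, the function $U(t):=\int_{0}^{t}|s|^{-2/(a-1)}\dif s$ is well defined. Put
\[
u(x):=\Big(U\Big(\frac{x_{2}}{\ell(x_{1})}\Big)+\one_{\{x_{2}>0\}}\Big)e_{1}.
\]
Then $u\in\bv\cap\lebe^{\infty}(\Omega;\R^{n})$, and $\E^{s}u$ is $e_{1}\odot e_{2}$ times the measure $\Haus^{n-1}$ on $\{x_{2}=0\}$. For $x_{2}\neq0$, the coordinates of $\mathscr{E}u(x)$ are given by $q>0$ and
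\[
q^{1-a}=\beta(x_{1})x_{2}^{2},\qquad\zeta_{1}/q=\alpha(x_{1})x_{2},\qquad\zeta_{i}=0\quad(i\geq2).
\]
So $\mathscr{E}u(x)$ lies in the region of \eqref{eq:cone} if $\Omega$ is small.

\emph{Step 2. The stress.} Differentiating \eqref{eq:cone}, we find that the only non-zero entries of $\sigma:=f'(\mathscr{E}u)$ are
\[
\sigma_{11}=\alpha x_{2},\qquad\sigma_{12}=\sigma_{21}=1-\big(\tfrac12\alpha^{2}+\beta\big)x_{2}^{2},\qquad\sigma_{22}=\tfrac13\big(\alpha^{3}-(a-5)\alpha\beta\big)x_{2}^{3}.
\]
Thus $\sigma$ extends smoothly to $\overline\Omega$. By \eqref{eq:ode},
\begin{align*}
\partial_{1}\sigma_{11}+\partial_{2}\sigma_{12}&=(\alpha'-\alpha^{2}-2\beta)\,x_{2}=0,\\
\partial_{1}\sigma_{21}+\partial_{2}\sigma_{22}&=\big(-\alpha\alpha'-\beta'+\alpha^{3}-(a-5)\alpha\beta\big)x_{2}^{2}=0.
\end{align*}
By convexity of $f$ and continuity of $\sigma$, we have $\langle\sigma(x),z\rangle\leq f^{\infty}(z)$ for all $x\in\overline\Omega$ and all $z$. On $\{x_{2}=0\}$ we have $\langle\sigma,e_{1}\odot e_{2}\rangle=1=f^{\infty}(e_{1}\odot e_{2})$.

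\emph{Step 3. Minimality.} Let $u_{0}\in\sobo^{1,1}(\Omega;\R^{n})$ have the same trace as $u$. For $v\in\bd(\Omega)$, convexity of $f$ gives
\[
\overline F_{u_{0}}[v]\geq\int_{\Omega}\big(f(\mathscr{E}u)-\langle\sigma,\mathscr{E}u\rangle\big)\dif x+\int_{\Omega}\langle\sigma,\mathrm{d}\E v\rangle+\int_{\partial\Omega}\langle\sigma,(u_{0}-v)\odot\nu_{\partial\Omega}\rangle\dif\Haus^{n-1},
\]
with equality for $v=u$ by Step 2. Since $\operatorname{div}\sigma=0$, the Gauss--Green formula shows that the right-hand side does not depend on $v$. Hence $u\in\gm(F;u_{0})$.
\end{proof}

\section{Higher integrability and the proof of Theorem~\ref{thm:main}\ref{it:sub}}\label{sec:sub}
\subsection{Strategy and setup}\label{sec:setup}
In \cite{Gm20}, Proposition~\ref{prop:visc} is combined with Sobolev's inequality, which leads to the condition $a<1+\frac2n$. In \cite{Bi,BS,BEG}, the Euler--Lagrange system is tested with $u$ times a function of the (symmetric) gradient, which requires a bound on $u$. We use the second order estimate in a third way: for $a\leq3$, it says that the set where $|\sg(u)|$ is large has small content $\cont$. Most lines miss such a set, and this rules out a singular part. Next, the strain along most lines controls $u$ at most points, and minimality turns this into the statement that sets of small content carry little energy.

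For the rest of this section and in Section~\ref{sec:crit}, let $1<a\leq3$ and $u\in\gm_{\locc}(F)$. Since $r^{-1}u(x_{0}+r\,\cdot)$ is again a local generalised minimiser, we assume that the ball in Theorem~\ref{thm:main} is $B_{1}$. Thus
\[
B_{15}\Subset\Omega,\qquad m=1+|\E u|(B_{15})/|B_{15}|.
\]
We put $w:=1+|\mathscr{E}u|$ and, for $t\geq1$,
\[
\psi_{a}(t):=t^{\frac{3-a}{2}}\quad\text{if }a<3,\qquad\psi_{3}(t):=\log t.
\]

\subsection{Absence of singular parts}
\begin{proposition}\label{prop:LD}
In the above situation, the following hold.
\begin{enumerate}
\item\label{it:LD1} $u\in\ld(B_{3})$.
\item\label{it:LD2} $\psi_{a}(w)\in\bv(B_{3})$ and $\|\psi_{a}(w)\|_{\bv(B_{3})}\leq Cm$.
\item\label{it:LD3} If the approximate gradient $\nabla u$ is integrable on $B_{1}$, then $u\in\sobo^{1,1}(B_{1};\R^{n})$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1. Compactness.} Take $(v_{j})$ from Proposition~\ref{prop:visc} with $B=B_{3}$, and put $w_{j}=1+|\sg(v_{j})|$. By the Cauchy--Schwarz inequality,
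\begin{equation}\label{eq:CS}
\limsup_{j\to\infty}\int_{B_{3}}w_{j}^{\frac{1-a}{2}}|\nabla\sg(v_{j})|\dif x\leq\limsup_{j\to\infty}\Big(\int_{B_{3}}w_{j}\dif x\int_{B_{3}}\frac{|\nabla\sg(v_{j})|^{2}}{w_{j}^{a}}\dif x\Big)^{\frac12}\leq Cm.
\end{equation}
The identity $\partial_{i}\partial_{k}v^{l}=\partial_{i}\sg_{kl}(v)+\partial_{k}\sg_{il}(v)-\partial_{l}\sg_{ik}(v)$ gives $|\nabla^{2}v_{j}|\leq c|\nabla\sg(v_{j})|$. Since $a\leq3$, we also have $w_{j}^{(a-1)/2}\leq1+|\nabla v_{j}|$. Hence $|\nabla^{2}v_{j}|/(1+|\nabla v_{j}|)$ is bounded in $\lebe^{1}(B_{3})$. Therefore
\[
h_{j}:=\log(1+|\nabla v_{j}|)\qquad\text{and}\qquad Q_{j}:=\frac{\nabla v_{j}}{1+|\nabla v_{j}|}
\]
are bounded in $\sobo^{1,1}(B_{3})$; the $\lebe^{1}$-bound for $h_{j}$ follows from \eqref{eq:weak}. Note that $\nabla v_{j}=e^{h_{j}}Q_{j}$. By Rellich's theorem, we may pass to a subsequence such that $v_{j}\to u$ and $\nabla v_{j}\to P$ almost everywhere, for some measurable $P\colon B_{3}\to\R^{n\times n}$. The symmetric part $P^{\mathrm{sym}}$ is integrable by Fatou's lemma.

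\emph{Step 2. Restriction to chords.} Fix $\xi\in\Sph$. For almost every chord $I$ of $B_{3}$ in direction $\xi$, the following hold by Fubini's theorem and Fatou's lemma: all $v_{j}$ and $h_{j}$ belong to $\sobo^{1,1}(I)$, the convergences from Step 1 hold almost everywhere on $I$, and $\liminf_{j}\|h_{j}\|_{\sobo^{1,1}(I)}<\infty$. Since $\sobo^{1,1}(I)\hookrightarrow\lebe^{\infty}(I)$, a subsequence of $(\nabla v_{j})$, depending on $I$, is bounded in $\lebe^{\infty}(I)$. By dominated convergence, $u|_{I}$ has a Lipschitz representative with derivative $P\xi$.

Integrating by parts on chords, we see that
\begin{equation}\label{eq:ACL}
\partial_{\xi}\langle u,b\rangle=\langle P\xi,b\rangle\qquad\text{in }\mathscr{D}'(\omega)
\end{equation}
for every $b\in\R^{n}$ and every open $\omega\subset B_{3}$ on which $\langle P\xi,b\rangle$ is integrable. The choice $b=\xi$, $\omega=B_{3}$ is always admissible. By polarisation, $\E u=P^{\mathrm{sym}}\Leb^{n}$ on $B_{3}$, which is \ref{it:LD1}.

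It follows that $w_{j}\to w$ almost everywhere. As $0\leq\psi_{a}(t)\leq t$ and $0\leq\psi_{a}'(t)\leq t^{(1-a)/2}$, assertion \ref{it:LD2} follows from \eqref{eq:CS} by compactness and lower semicontinuity in $\bv$. Finally, $u$ coincides with a $\hold^{1}$-map outside a set of arbitrarily small measure \cite[3.1.16]{Federer}. Hence its derivatives along chords agree almost everywhere with the approximate ones, that is, $P=\nabla u$. Now \eqref{eq:ACL} gives \ref{it:LD3}.
\end{proof}

Applying \ref{it:LD1} around every point, we obtain $u\in\ld_{\locc}(\Omega)$. From now on, let
\[
\mu:=w\one_{B_{15}}\Leb^{n},\qquad\Theta(x):=\sup_{\rho>0}\frac{\mu(B(x,\rho))}{\rho^{n-1}}.
\]
The total mass of $\mu$ is $M:=|B_{15}|\,m$.

\subsection{The energy of sets of small content}
\begin{lemma}\label{lem:thin}
There are $\delta_{0}=\delta_{0}(n)>0$ and $C_{0}=C_{0}(n,c_{1},c_{2},\gamma)$ with the following property. Let $B$ be a ball of radius $r$ with $2B\subset B_{15}$, let $0<\delta<\delta_{0}$, and let $A\subset2B$ be a Borel set with $\cont(A)\leq\delta r^{n-1}$. Then
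\[
\mu(B)\leq C_{0}\,\delta^{\frac1n}\mu(2B)+\frac{C_{0}}{\delta}\,\mu(2B\setminus A).
\]
\end{lemma}
\begin{proof}
Since $u\in\ld_{\locc}(\Omega)$ and $|f'|\leq c_{2}$, we have $\int\langle f'(\sg(u)),\sg(\varphi)\rangle\dif x=0$ for all compactly supported $\varphi\in\ld(\Omega)$. Take $\varphi=\chi(u-\pi)$, where $\pi\in\Rig$ and $\chi$ is a cut-off function between $B$ and $2B$. As $\langle f'(z),z\rangle\geq f(z)-f(0)\geq c_{1}|z|-\gamma-c_{2}$, we get
\begin{equation}\label{eq:cacc}
\mu(B)\leq C(n,c_{1},c_{2},\gamma)\Big(r^{n}+\frac1r\int_{2B}|u-\pi|\dif x\Big).
\end{equation}
For small $\delta_{0}$, the first part of \eqref{eq:hit} gives $r^{n}\leq c|2B\setminus A|\leq c\mu(2B\setminus A)$.

To choose $\pi$, put $\tau:=\delta^{-1}r^{1-n}\mu(2B\setminus A)$. Apply \eqref{eq:hit} to $A$ and \eqref{eq:segment} to $w\one_{2B\setminus A}$. They show that, for all pairs $(x,y)\in2B\times2B$ outside a set of measure at most $c\delta r^{2n}$, the segment $[x,y]$ misses $A$ and $\int_{[x,y]}w\dif\Haus^{1}\leq\tau$. By \eqref{eq:slice} and Lemma~\ref{lem:KP}, there are $\pi\in\Rig$ and $X\subset2B$ with $|X|\leq c\delta r^{n}$ and $|u-\pi|\leq c\tau$ on $2B\setminus X$.

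Let $\pi'$ be given by \eqref{eq:SP} on $2B$. By H\"older's inequality and \eqref{eq:rigid},
\begin{align*}
\int_{2B}|u-\pi|\dif x&\leq c\tau r^{n}+|X|^{\frac1n}\|u-\pi'\|_{\lebe^{n/(n-1)}(2B)}+|X|\sup_{2B}|\pi-\pi'|\\
&\leq c\tau r^{n}+c\delta^{\frac1n}r\mu(2B)+c\delta\Big(\int_{2B}|u-\pi|\dif x+r\mu(2B)\Big).
\end{align*}
For small $\delta_{0}$ the last integral can be absorbed, and \eqref{eq:cacc} gives the claim.
\end{proof}

For bounded $u$, inequality \eqref{eq:cacc} shows that $\Theta$ is locally bounded. The next proposition is the substitute for this fact that holds for all minima.

\begin{proposition}\label{prop:density}
There is $\kappa=\kappa(n,c_{1},c_{2},\gamma)\in(0,\frac14)$ such that
\begin{align}
\mu(B_{2}\cap\{\Theta>t\})&\leq Cm\,(m/t)^{4\kappa}&&\text{for all }t>0,\label{eq:tailTheta}\\
\mu(A)&\leq Cm\,\cont(A)^{4\kappa}&&\text{for all Borel sets }A\subset B_{2}.\label{eq:content}
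\end{align}
\end{proposition}
\begin{proof}
Let $U_{t}:=\{\Theta>t\}$, which is an open set. Fix $K\geq4^{n-1}$ so large that $\delta:=15^{n-1}/K$ satisfies $\delta<\delta_{0}$ and $2^{n-1}C_{0}\delta^{1/n}\leq\frac12$.

\emph{Step 1. Stopping balls.} Let $t\geq M$, $s\leq3$ and $x\in U_{t}\cap B_{s}$. Let $r$ be the largest radius with $\mu(B(x,r))\geq tr^{n-1}$, and put $B=B(x,r)$. Then
\begin{equation}\label{eq:stop}
r\leq\varrho(t):=(M/t)^{\frac{1}{n-1}},\qquad\mu(B)=tr^{n-1},\qquad\mu(kB)\leq k^{n-1}\mu(B)\quad\text{for }k\geq1.
\end{equation}
Let $y\in2B$. Since $B\subset B(y,3r)$, we have $\Theta(y)\geq3^{1-n}t$. Hence $2B\subset U_{t/K}$.

For $\rho\geq r$ we have $B(y,\rho)\subset B(x,3\rho)$, and so $\mu(B(y,\rho))\leq3^{n-1}t\rho^{n-1}$. Therefore every $y\in U_{Kt}\cap2B$ is the centre of a ball $B(y,\rho)\subset3B$ with $\mu(B(y,\rho))>Kt\rho^{n-1}$. By Vitali's lemma and \eqref{eq:stop},
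\[
\cont(U_{Kt}\cap2B)\leq\frac{5^{n-1}\mu(3B)}{Kt}\leq\delta r^{n-1}.
\]
Lemma~\ref{lem:thin}, \eqref{eq:stop} and the choice of $K$ now give
\begin{equation}\label{eq:stop2}
\mu(B)\leq2C_{0}\delta^{-1}\mu\big(2B\cap(U_{t/K}\setminus U_{Kt})\big).
\end{equation}

\emph{Step 2. Hole-filling.} Select stopping balls $B^{i}$ such that the $2B^{i}$ are disjoint and the $10B^{i}$ cover $U_{t}\cap B_{s}$. With $C_{1}:=2\cdot10^{n-1}C_{0}/\delta$, we obtain from \eqref{eq:stop} and \eqref{eq:stop2} that
\[
\mu(U_{Kt}\cap B_{s})\leq\mu(U_{t}\cap B_{s})\leq C_{1}\,\mu\big((U_{t/K}\setminus U_{Kt})\cap B_{s+2\varrho(t)}\big).
\]
Adding $C_{1}\mu(U_{Kt}\cap B_{s})$ to both sides gives
\[
\mu(U_{Kt}\cap B_{s})\leq\vartheta\,\mu(U_{t/K}\cap B_{s+2\varrho(t)}),\qquad\vartheta:=\frac{C_{1}}{C_{1}+1}<1.
\]
We apply this with $t=K^{2i+1}M$ for $i=k-1,\dots,0$, starting from $s=2$. The radii stay below $3$, because $\sum_{i}2\varrho(K^{2i+1}M)\leq\sum_{i}2\cdot4^{-2i-1}<1$. Thus $\mu(U_{K^{2k}M}\cap B_{2})\leq\vartheta^{k}M$ for all $k\geq0$. With $\theta:=\log(1/\vartheta)/(2\log K)$, it follows that
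\begin{equation}\label{eq:theta}
\mu(U_{t}\cap B_{2})\leq Cm\,(m/t)^{\theta}\qquad\text{for all }t>0.
\end{equation}
Define $\kappa$ by $4\kappa=\theta/(1+\theta)$. Then \eqref{eq:tailTheta} follows for $t\geq m$, and it is trivial for $t<m$.

\emph{Step 3. Proof of \eqref{eq:content}.} A ball of radius $\rho$ that contains a point outside $U_{t}$ has $\mu$-measure at most $t(2\rho)^{n-1}$. Hence $\mu(A\setminus U_{t})\leq2^{n-1}t\,\cont(A)$. We may assume $\cont(A)>0$. Now add \eqref{eq:theta} and choose $t=m\,\cont(A)^{-1/(1+\theta)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}\ref{it:sub}}
Multiply $\psi_{a}(w)$ by a cut-off function between $B_{2}$ and $B_{3}$ and apply Lemma~\ref{lem:box}. By Proposition~\ref{prop:LD}\ref{it:LD2}, the set $B_{2}\cap\{\psi_{a}(w)>t\}$ has content at most $Cm/t$ up to a Lebesgue null set. Since $\mu\ll\Leb^{n}$, estimate \eqref{eq:content} yields
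\begin{equation}\label{eq:tailw}
\mu(B_{2}\cap\{\psi_{a}(w)>t\})\leq Cm\,(m/t)^{4\kappa}\qquad\text{for all }t>0.
\end{equation}
Consequently, for all $1<a\leq3$,
\begin{equation}\label{eq:higher}
\int_{B_{2}}w\,\psi_{a}(w)^{2\kappa}\dif x\leq m^{2\kappa}M+Cm^{1+4\kappa}\int_{m}^{\infty}t^{-1-2\kappa}\dif t\leq Cm^{1+2\kappa}.
\end{equation}
If $a<3$, the integrand on the left is $w^{p}$ with $p=1+\kappa(3-a)>1$. By Korn's inequality, $u\in\sobo^{1,p}(B_{1};\R^{n})$ and $\|\nabla u\|_{\lebe^{p}(B_{1})}\leq C(\|\sg(u)\|_{\lebe^{p}(B_{1})}+\|u\|_{\lebe^{1}(B_{1})})$. This proves Theorem~\ref{thm:main}\ref{it:sub}.\qed

\section{A Korn-type inequality and the proof of Theorem~\ref{thm:korn}}\label{sec:korn}
Minimality plays no role in this section. Let $u\in\ld(\R^{n})$, let $\nabla u$ be its approximate gradient, and put $g:=|\sg(u)|$.

\subsection{Korn's inequality outside a small set}
For $r>0$ let
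\[
g^{*}_{r}(x,\xi):=\sup_{0<s\leq2r}\frac1s\int_{0}^{s}g(x+t\xi)\dif t.
\]
The following lemma is in the spirit of the Korn inequality for maps with small jump set of \textsc{Cagnetti, Chambolle \& Scardia} \cite{CCS}. Its last step uses the familiar fact that the Jacobian of a strongly monotone map controls its gradient; cf.\ \textsc{Alberti \& Ambrosio} \cite{AA}.

\begin{lemma}\label{lem:kornmeasure}
Let $B$ be a ball of radius $r$, and let $T,\delta>0$ be such that
\[
|\{(x,\xi)\in3B\times\Sph\colon g_{r}^{*}(x,\xi)>T\}|\leq\delta|B|.
\]
Then there are $\pi\in\Rig$ and a measurable set $G\subset B$ with
\[
|B\setminus G|\leq c\delta|B|,\qquad|u-\pi|\leq cTr\ \text{ on }G,\qquad\int_{G}|\nabla u-\nabla\pi|^{2}\dif x\leq cT^{2}|B|.
\]
\end{lemma}
\begin{proof}
By scaling, let $B=B_{1}$ and $T=1$. Call a pair $(x,z)$ \emph{bad} if $|d_{u}(x,z)|>|x-z|^{2}$. For $x\in B_{3}$ let $b(x)$ be the measure of $\{\xi\colon g_{1}^{*}(x,\xi)>1\}$, and let $b=0$ outside $B_{3}$. By \eqref{eq:slice} and polar coordinates, almost every $x\in B_{3}$ satisfies
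\begin{equation}\label{eq:bad}
|\{z\in B(x,s)\colon(x,z)\text{ is bad}\}|\leq b(x)|B_{s}|\qquad\text{for all }0<s\leq2.
\end{equation}
Let $G$ be the set of $x\in B_{1}$ that satisfy \eqref{eq:bad}, $b(x)\leq\theta$ and $\Max b(x)\leq\theta$, where $\theta=\theta(n)>0$ is fixed below. Since $\int b\dif x\leq\delta|B_{1}|$, the maximal inequality gives $|B_{1}\setminus G|\leq c\delta$.

\emph{Step 1. A two-point estimate.} We claim that
\begin{equation}\label{eq:twopoint}
|d_{u}(x,y)|\leq8|x-y|^{2}\qquad\text{for all }x,y\in G.
\end{equation}
Let $\rho:=|x-y|>0$ and let $o$ be the midpoint of $[x,y]$. In the hyperplane through $o$ orthogonal to $x-y$, take a regular simplex with centre $o$ whose $n$ vertices have distance $\rho/4$ from $o$. Let $V_{1},\dots,V_{n}$ be the balls of radius $c_{*}\rho$ around these vertices. If $c_{*}=c_{*}(n)$ is small, they lie in $B(o,\rho/2)$, and for any $z_{i}\in V_{i}$ we can write
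\[
\alpha x+(1-\alpha)y=\sum_{i}t_{i}z_{i}\qquad\text{with }\tfrac14\leq\alpha\leq\tfrac34,\quad t_{i}\geq0,\quad\sum_{i}t_{i}=1.
\]
If points $p_{k}$ and weights $s_{k}$ satisfy $\sum s_{k}=0$ and $\sum s_{k}p_{k}=0$, then expanding the products shows that $\sum_{k,l}s_{k}s_{l}\,d_{u}(p_{k},p_{l})=0$. In our case this reads
\begin{equation}\label{eq:frame}
\alpha(1-\alpha)d_{u}(x,y)=\sum_{i}t_{i}\big(\alpha\, d_{u}(x,z_{i})+(1-\alpha)d_{u}(y,z_{i})\big)-\sum_{i<j}t_{i}t_{j}\,d_{u}(z_{i},z_{j}).
\end{equation}
Choose the $z_{i}\in V_{i}$ independently and uniformly. All distances between the points $x,y,z_{i}$ are at most $\rho<2$. By \eqref{eq:bad}, each pair $(x,z_{i})$ or $(y,z_{i})$ is bad with probability at most $c\theta$. Each pair $(z_{i},z_{j})$ is bad with probability at most $c\fint_{V_{i}}b\leq c\Max b(x)\leq c\theta$. If $\theta$ is small, there is thus a choice for which none of these pairs is bad. The right-hand side of \eqref{eq:frame} is then at most $\frac32\rho^{2}$ in modulus, and \eqref{eq:twopoint} follows.

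\emph{Step 2. The area formula.} By \eqref{eq:twopoint} and Lemma~\ref{lem:KP}, after removing from $G$ a set of measure at most $c\delta$, we have $|u-\pi|\leq c$ on $G$ for some $\pi\in\Rig$. Put $v(x):=u(x)-\pi(x)+9x$. Then
\[
|x-y|^{2}\leq d_{v}(x,y)\leq17|x-y|^{2}\qquad\text{for }x,y\in G.
\]
Hence $v$ is injective on $G$. Split $\nabla v=S+W$ into its symmetric and skew-symmetric parts. The eigenvalues of $S$ lie in $[1,17]$ at every density point of $G$ where $v$ is approximately differentiable. The matrix $W':=S^{-1/2}WS^{-1/2}$ is skew-symmetric, and so
\[
\det\nabla v=\det S\,\det(\mathrm{Id}+W')\geq1+\tfrac12|W'|^{2}\geq\tfrac1c|\nabla u-\nabla\pi|^{2}\qquad\text{a.e. on }G.
\]
Up to a null set, $G$ is a countable disjoint union of measurable sets on which $v$ is Lipschitz \cite[3.1.8]{Federer}. Since $v$ is injective and $|v|\leq c$ on $G$, the area formula gives $\int_{G}\det\nabla v\dif x\leq c$.
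\end{proof}

\subsection{Enclosed rotations}
For $t>0$ put
\[
A_{t}:=\{x\colon|\nabla u(x)|>t\},\qquad N_{t}:=\{(x,\xi)\colon\Nax g(x,\xi)>t\}.
\]
The next lemma says that a region of large gradient which is surrounded by a region of small gradient sees strain on \emph{both} sides, along many lines. The idea of detecting a deviation from half-space geometry on lines, and then summing over scales line by line, is borrowed from the quantitative differentiation of \textsc{Cheeger, Kleiner \& Naor} \cite{CKN}.

\begin{lemma}\label{lem:cavity}
For each $\delta\in(0,1)$ there is $\eta=\eta(n,\delta)>0$ with the following property. If a ball $B$ and $t>0$ satisfy $|A_{3t}\cap B|\geq\delta|B|$ and $|A_{t}\cap5B|\leq\frac12|B|$, then
\[
|N_{\eta t}\cap(6B\times\Sph)|\geq\eta|B|.
\]
\end{lemma}
\begin{proof}
By scaling, let $B=B_{1}$ and $t=1$. Let $\rho\in(0,\frac13)$ be small in terms of $n$ and $\delta$, put $\eta:=\rho^{2n}$, and suppose that
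\begin{equation}\label{eq:contra}
|N_{\eta}\cap(B_{6}\times\Sph)|<\eta|B_{1}|.
\end{equation}

\emph{Step 1. Most short segments carry little strain.} Let $I$ be a chord of $B_{6}$ in direction $\xi$ on which $g$ is integrable. Let $J$ be the set of $x\in I$ such that the integral of $g$ over each component of $I\setminus\{x\}$ exceeds $12\eta$. Then $J$ is an interval, possibly empty, and $\int_{I\setminus J}g\dif\Haus^1\leq24\eta$. Taking $r=12$ in \eqref{eq:N}, we see that $J\times\{\xi\}\subset N_{\eta}$.

If $x\in I\cap B_{5}$ has distance more than $2\rho$ from $J$, then $[x,x+2\rho\xi]\subset I\setminus J$. The one-dimensional maximal inequality for $g\one_{I\setminus J}$ therefore gives
\[
\Haus^{1}(\{x\in I\cap B_{5}\colon g_{\rho}^{*}(x,\xi)>\rho^{2}\})\leq\Haus^{1}(J)+4\rho+c\eta\rho^{-2}.
\]
Integrating over all chords and directions and using \eqref{eq:contra}, we obtain
\begin{equation}\label{eq:short}
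|\{(x,\xi)\in B_{5}\times\Sph\colon g_{\rho}^{*}(x,\xi)>\rho^{2}\}|\leq c\rho.
\end{equation}

\emph{Step 2. Most small balls move almost rigidly.} Call $x\in B_{4}$ \emph{regular} if the set in \eqref{eq:short} meets $B(x,3\rho)\times\Sph$ in measure at most $\sqrt\rho\,|B_{\rho}|$. By Fubini's theorem, the other points of $B_{4}$ form a set of measure at most $c\sqrt\rho$. For regular $x$, Lemma~\ref{lem:kornmeasure} with $T=\rho^{2}$ and Chebyshev's inequality give $\pi_{x}\in\Rig$ and $G_{x}\subset B(x,\rho)$ with
\begin{equation}\label{eq:regular}
|B(x,\rho)\setminus G_{x}|\leq c\sqrt\rho\,|B_{\rho}|,\qquad|u-\pi_{x}|\leq c\rho^{3}\ \text{ and }\ |\nabla u-\nabla\pi_{x}|\leq\tfrac12\ \text{ on }G_{x}.
\end{equation}

\emph{Step 3. Three collinear balls.} Let $\phi_{s}(x):=|A_{s}\cap B(x,\rho)|/|B_{\rho}|$. Our hypotheses imply
\[
\int_{B_{2}}\phi_{3}\dif x\geq\delta|B_{1}|,\qquad\int_{B_{4}}\phi_{1}\dif x\leq\tfrac12|B_{1}|.
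\]
There is a regular point $x_{0}\in B_{2}$ for which $G_{x_{0}}$ meets $A_{3}$, since otherwise the first integral would be at most $c\sqrt\rho$. Let $Y$ be the set of points of $B_{4}$ that are not regular or satisfy $\phi_{1}\geq\frac12$. Then $|Y|\leq|B_{1}|+c\sqrt\rho<\frac32|B_{1}|$. As $|B_{2}\setminus B_{1}|\geq3|B_{1}|$, there is $h\in B_{2}\setminus B_{1}$ such that both points $x_{\pm}:=x_{0}\pm h$ lie in $B_{4}\setminus Y$. In particular, neither of the sets $G_{x_{\pm}}$ is contained in $A_{1}$.

Write $\pi_{0},\pi_{\pm}$ and $G_{0},G_{\pm}$ for the objects belonging to $x_{0},x_{\pm}$. By \eqref{eq:regular}, $|\nabla\pi_{0}|\geq\frac52$ and $|\nabla\pi_{\pm}|\leq\frac32$. Hence
\begin{equation}\label{eq:gap}
|\nabla\pi_{\pm}-\nabla\pi_{0}|\geq1.
\end{equation}

\emph{Step 4. Conclusion.} On $Z:=B(x_{0},\frac\rho2)\times B(h,\frac\rho2)$ consider the quadratic polynomials
\[
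q_{\pm}(x,k):=\langle\pi_{\pm}(x\pm k)-\pi_{0}(x),k\rangle=\langle(\pi_{\pm}-\pi_{0})(x),k\rangle.
\]
A non-zero polynomial vanishes only on a null set. By compactness, a polynomial of degree at most two with coefficient vector of norm at least one therefore has modulus at least $1/c$ on three quarters of $B_{1}\times B_{1}$. By \eqref{eq:gap} and scaling, both $|q_{+}|$ and $|q_{-}|$ are at least $\rho^{2}/c$ on one half of $Z$. By \eqref{eq:regular}, we have $x\in G_{0}$ and $x\pm k\in G_{\pm}$ for all $(x,k)\in Z$ outside a set of measure at most $c\sqrt\rho\,|Z|$. So there is $Z'\subset Z$ with $|Z'|\geq\frac13|Z|$ on which, for both signs,
\[
|d_{u}(x\pm k,x)|\geq|q_{\pm}(x,k)|-c\rho^{3}\geq\rho^{2}/c.
\]
Since $\frac12<|k|<3$ on $Z$, inequality \eqref{eq:slice} shows that $\Nax g(x,k/|k|)\geq\rho^{2}/c>\eta$ for almost every $(x,k)\in Z'$. Each ray from the origin meets $B(h,\frac\rho2)$ in length at most $\rho$. Polar coordinates in $k$ thus give
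\[
|N_{\eta}\cap(B_{6}\times\Sph)|\geq\frac{|Z'|}{c\rho}\geq\frac{\rho^{2n-1}}{c}.
\]
For small $\rho$ this contradicts \eqref{eq:contra}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:korn}}
We prove a good-$\lambda$ inequality in the manner of \textsc{Burkholder \& Gundy} \cite{BuGu}. Let $\delta:=(12\cdot30^{n})^{-1}$, take $\eta$ from Lemma~\ref{lem:cavity}, and let $t>0$. Since $u$ has compact support, $|A_{t}|$ is bounded independently of $t$.

Around each density point of $A_{3t}$ there is a largest ball $B$ with $|A_{3t}\cap B|\geq\delta|B|$, and the radii of these balls are bounded. Select balls $B^{i}$ among them such that the $6B^{i}$ are disjoint and the $30B^{i}$ cover almost all of $A_{3t}$. By maximality, $|A_{3t}\cap30B^{i}|\leq\delta|30B^{i}|=\frac{1}{12}|B^{i}|$. For each $i$, either $|A_t\cap 5B^i|>\frac12|B^i|$ or Lemma~\ref{lem:cavity} applies. In both cases,
\[
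|B^{i}|\leq2|A_{t}\cap6B^{i}|+\eta^{-1}|N_{\eta t}\cap(6B^{i}\times\Sph)|.
\]
Summing over $i$ gives $|A_{3t}|\leq\frac16|A_{t}|+\frac{1}{12\eta}|N_{\eta t}|$. Integrating over $0<t<T$, we find
\[
\frac13\int_{0}^{3T}|A_{t}|\dif t\leq\frac16\int_{0}^{T}|A_{t}|\dif t+\frac{1}{12\eta^{2}}\int_{\R^{n}}\int_{\Sph}\Nax g\dif\xi\dif x.
\]
The first term on the right is finite and can be absorbed. Letting $T\to\infty$ finishes the proof.\qed

\section{The borderline case and the proof of Theorem~\ref{thm:main}\ref{it:crit}}\label{sec:crit}
\subsection{A one-dimensional estimate}
For a function $g\geq 0$ on $\R$, let $\Nax g(x)$ be given by \eqref{eq:N} with $\xi=1$.

\begin{lemma}\label{lem:1D}
Let $I$ be a bounded open interval, and let $g\colon I\to(0,\infty)$ satisfy $\log g\in\bv(I)$. Extend $g$ by zero, and put $L:=\int_{I}g\dif x$ and $V:=|\D\log g|(I)$. Then
\[
\int_{I}\Nax g\dif x\leq c\big(L\log(2+L)+V\big).
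\]
\end{lemma}
\begin{proof}
For $s\in2^{\mathbb{Z}}$ and $x\in I$, call $r>0$ \emph{admissible} if $\int_{x}^{x+r}g\geq s$ and $\int_{x-r}^{x}g\geq s$. Let $\Nax_{s}(x)$ be the supremum of $s/r$ over the admissible $r$, and zero if there is none. Then $\Nax g\leq2\sup_{s}\Nax_{s}$, and $\Nax_{s}=0$ for $s>L$.

Fix $s\leq L$. Cut $I$ from left to right into at most $2L/s$ intervals $J$ with $\int_{J}g=s$, except that the last one may carry less. If $x\in J$ and $r$ is admissible, then $J\subset[x-r,x+r]$ because $g>0$ on $I$. Hence
\begin{equation}\label{eq:J}
\int_{J}\Nax_{s}\dif x\leq2s,\qquad\text{and so}\qquad\int_{I}\Nax_{s}\dif x\leq4L.
\end{equation}
Let $J^{*}$ be the open interval formed by $J$ and its neighbours. Call $J$ \emph{rough} if $|\D\log g|(J^{*})>1$. There are at most $3V$ rough intervals. Suppose that $J$ is not rough, $x\in J$ and $r$ is admissible. The least $r'$ with $\int_{x}^{x+r'}g=s$ satisfies $r'\leq r$ and $(x,x+r')\subset J^{*}$. Thus $s/r\leq\operatorname{ess\,sup}_{J^{*}}g$, and therefore $\Nax_{s}\leq e\,g$ almost everywhere on $J$.

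For $s<1$ we use this bound, together with the first part of \eqref{eq:J} on the rough intervals. For $s\geq1$ we use the second part of \eqref{eq:J}. Summing over dyadic $s$,
\[
\int_{I}\sup_{s}\Nax_{s}\dif x\leq eL+\sum_{s<1}6Vs+\sum_{1\leq s\leq L}4L\leq c\big(L\log(2+L)+V\big).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}\ref{it:crit}}
We return to the setting of Section~\ref{sec:sub} with $a=3$. The estimate for $\sg(u)$ is \eqref{eq:higher}, so it remains to bound $\nabla u$.

\emph{Step 1. Reduction to a Riesz potential.} Put $\widetilde w:=w\one_{B_{2}}$ and $X(x,\xi):=\int_{\R}\widetilde w(x+t\xi)\dif t$. By Proposition~\ref{prop:LD}\ref{it:LD2} and the slicing theory for $\bv$ \cite[Sec.~3.11]{AFP}, Lemma~\ref{lem:1D} applies to $w$ on almost every chord of $B_{2}$. For each direction, the variations $V$ integrate to at most $|\D\log w|(B_{2})\leq Cm$. Hence
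\[
\int_{B_{2}}\int_{\Sph}\Nax\widetilde w\dif\xi\dif x\leq c\int_{B_{2}}\int_{\Sph}\log(2+X(x,\xi))\dif\xi\dif\mu(x)+Cm.
\]
By Jensen's inequality, the inner integral on the right is at most $\log(2+\mathcal{I}(x))$, where
\[
\mathcal{I}(x):=\int_{\Sph}X(x,\xi)\dif\xi=c\int_{B_{2}}\frac{\mathrm{d}\mu(y)}{|x-y|^{n-1}}.
\]

\emph{Step 2. Estimate of the potential.} Let $W:=\Max(w\one_{B_{15}})$, so that $W\geq1$ on $B_{2}$. Splitting into dyadic annuli as in \textsc{Hedberg} \cite{Hedberg}, we get for $x\in B_{2}$
\[
\mathcal{I}(x)\leq c\sum_{k\geq-2}\min\{\Theta(x),2^{-k}W(x)\}\leq c\,(1+\Theta(x))(1+\log W(x)).
\]
By \eqref{eq:tailw} and the maximal inequality,
\[
\mu(B_{2}\cap\{\log W>2t\})\leq\mu(B_{2}\cap\{\log w>t\})+e^{t}|\{W>e^{2t}\}|\leq Cm\,(m/t)^{4\kappa}+cme^{-t}.
\]
In view of \eqref{eq:tailTheta}, both $h=\Theta$ and $h=\log W$ thus satisfy $\mu(B_{2}\cap\{h>t\})\leq Cm(m/t)^{4\kappa}$ for all $t>0$. For such a function,
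\[
\int_{B_{2}}\log(1+h)\dif\mu\leq M\log(1+m)+Cm\int_{m}^{\infty}\Big(\frac mt\Big)^{4\kappa}\frac{\mathrm{d}t}{t}\leq Cm\log(2+m).
\]
Since $\log(2+\mathcal{I})\leq c+\log(1+\Theta)+\log(1+\log W)$, Step 1 yields
\begin{equation}\label{eq:Nw}
\int_{B_{2}}\int_{\Sph}\Nax\widetilde w\dif\xi\dif x\leq Cm\log(2+m).
\end{equation}

\emph{Step 3. Conclusion.} Let $\pi$ be given by \eqref{eq:SP} on $B_{2}$, let $\chi$ be a cut-off function between $B_{1}$ and $B_{2}$, and put $\widetilde u:=\chi(u-\pi)\in\ld(\R^{n})$. Then $|\sg(\widetilde u)|\leq\widetilde w+k$, where $k:=|\nabla\chi|\,|u-\pi|$ satisfies $\|k\|_{\lebe^{n/(n-1)}}\leq cm$.

Since $B_{2}$ is convex, $\Nax|\sg(\widetilde u)|(x,\xi)=0$ for $x\notin B_{2}$. For $x\in B_{2}$ we have
\[
\Nax|\sg(\widetilde u)|(x,\xi)\leq\Nax\widetilde w(x,\xi)+2\Max_{\xi}k(x).
\]
Here $\Max_{\xi}$ is the one-dimensional centred maximal operator in direction $\xi$, which is bounded on $\lebe^{n/(n-1)}(\R^{n})$ uniformly in $\xi$. Theorem~\ref{thm:korn} and \eqref{eq:Nw} now give
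\[
\int_{B_{1}}|\nabla u-\nabla\pi|\dif x\leq\int_{\R^{n}}|\nabla\widetilde u|\dif x\leq Cm\log(2+m).
\]
By \eqref{eq:rigid} and \eqref{eq:SP}, $|\nabla\pi|\leq c\int_{B_{1}}|u|\dif x+cm$. This proves the asserted bound for the approximate gradient. By Proposition~\ref{prop:LD}\ref{it:LD3}, $u\in\sobo^{1,1}(B_{1};\R^{n})$. This finishes the proof of Theorem~\ref{thm:main}.\qed

\section{Remarks and extensions}\label{sec:ext}
\subsection{Full gradient functionals}
We deduce Corollary~\ref{cor:BV} by viewing a map $v\colon\Omega\to\R^{N}$ as an antiplane displacement in $n+N$ dimensions.

\begin{proof}[Proof of Corollary~\ref{cor:BV}]
\emph{Step 1. The integrand.} After adding a constant, $H\geq2$ and $H(P)$ is comparable to $1+|P|$. For $0<\delta\leq a-1$, define $\phi$ on $[1,\infty)$ by $\phi(1)=\phi'(1)=1$ and $\phi''(t)=\delta t^{-a}$. Then $1\leq\phi'\leq2$. The function $H_{0}:=\phi^{-1}\circ H$ is comparable to $1+|P|$ and has bounded gradient, uniformly in $\delta$. From
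\[
H''=\phi'(H_{0})H_{0}''+\delta H_{0}^{-a}\,H_{0}'\otimes H_{0}'
\]
we see that $H_{0}$ is $a$-elliptic if $\delta$ is small.

Write a symmetric $(n+N)\times(n+N)$-matrix as $z=(P,Q)$, where $P\in\R^{N\times n}$ is twice its lower left block and $Q$ consists of its two diagonal blocks. Put
\[
k(t,Q):=\phi\big(\sqrt{t^{2}+|Q|^{2}}\big),\qquad f(P,Q):=k(H_{0}(P),Q).
\]
The number $R:=(H_{0}(P)^{2}+|Q|^{2})^{1/2}$ is comparable to $1+|z|$, so $f$ satisfies \eqref{eq:LG}. The second derivative of $f$ in direction $(\dot P,\dot Q)$ equals
\[
\langle k''\,Y,Y\rangle+\phi'(R)\frac{H_{0}}{R}\langle H_{0}''\dot P,\dot P\rangle,\qquad Y:=(\langle H_{0}',\dot P\rangle,\dot Q).
\]
The eigenvalues of $k''$ are $\delta R^{-a}$ and $\phi'(R)/R$. Hence the first term is at least $R^{-a}|\dot Q|^{2}/C$. The second is at least $H_{0}^{1-a}R^{-1}|\dot P|^{2}/C\geq R^{-a}|\dot P|^{2}/C$. Both are at most $CR^{-1}(|\dot P|^{2}+|\dot Q|^{2})$. So $f$ is $a$-elliptic. Moreover, $f(P,Q)\geq f(P,0)=H(P)$.

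\emph{Step 2. Minimality.} Let $\Sigma=(0,1)^{N}$ and $u(x,y):=(0,v(x))\in\R^{n}\times\R^{N}$ on $\Omega\times\Sigma$. Then $\E u=(\D v\otimes\Leb^{N},0)$. Let $\omega\Subset\Omega$ be open, and let $\varphi=(\varphi_{1},\varphi_{2})\in\bd(\Omega\times\Sigma)$ have compact support in $\omega\times\Sigma$. Put $\overline\varphi(x):=\int_{\Sigma}\varphi_{2}(x,y)\dif y$.

The $P$-component of $\E\varphi$ is the measure $\D_{x}\varphi_{2}+(\D_{y}\varphi_{1})^{\top}$. Testing with functions of $x$ alone shows that its push-forward under $(x,y)\mapsto x$ is $\D\overline\varphi$. So $\overline\varphi$ is a $\bv$-map with compact support in $\omega$. By Jensen's inequality for convex functions of measures and the minimality of $v$,
\[
\int_{\omega\times\Sigma}f(\E(u+\varphi))\geq\int_{\omega}H(\D(v+\overline\varphi))\geq\int_{\omega}H(\D v)=\int_{\omega\times\Sigma}f(\E u).
\]
Thus $u$ is a local generalised minimiser, and Theorem~\ref{thm:main} in dimension $n+N$ gives the claim.
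\end{proof}

\subsection{Uniqueness}
The argument of \cite[Sec.~4.6]{Gm20} now applies in the whole range.

\begin{corollary}
Let $\Omega$ be connected and let $f$ be as in Theorem~\ref{thm:main}. Then any two elements of $\gm(F;u_{0})$ differ by a rigid deformation.
\end{corollary}
\begin{proof}
Let $u,v\in\gm(F;u_{0})$. Both belong to $\ld(\Omega)$. If $\sg(u)\neq\sg(v)$ on a set of positive measure, strict convexity of $f$ and convexity of $f^{\infty}$ give $\overline F_{u_{0}}[\frac{u+v}{2}]<\overline F_{u_{0}}[u]$, which is impossible. Hence $\sg(u-v)=0$.
\end{proof}

In the same way, Corollary~\ref{cor:BV} gives uniqueness up to additive constants for the Dirichlet problem on $\bv$ whenever $a\leq3$.

\subsection{The gain of integrability}
The number $\kappa$ comes from a hole-filling argument and is small. We do not know the best exponent $p$ for $1+\frac2n\leq a<3$. Nor do we know whether, for $a=3$, the bound $\nabla u\in\lebe\log\lebe_{\locc}$ of \cite{BEG} persists for unbounded minima.

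\begin{thebibliography}{99}
\bibitem{AA} G.~Alberti, L.~Ambrosio, A geometrical approach to monotone functions in $\R^{n}$. Math. Z. 230 (1999), 259--316.
\bibitem{ACD} L.~Ambrosio, A.~Coscia, G.~Dal Maso, Fine properties of functions with bounded deformation. Arch. Ration. Mech. Anal. 139 (1997), 201--238.
\bibitem{AFP} L.~Ambrosio, N.~Fusco, D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.
\bibitem{BEG} L.~Beck, F.~Eitler, F.~Gmeineder, Gradient integrability for bounded BD-minimizers. arXiv:2412.16131.
\bibitem{BGS} L.~Beck, F.~Gmeineder, M.~Sch\"affner, Non-uniformly elliptic variational problems on BV. arXiv:2601.23195.
\bibitem{BS} L.~Beck, T.~Schmidt, On the Dirichlet problem for variational integrals in BV. J. Reine Angew. Math. 674 (2013), 113--194.
\bibitem{Bi} M.~Bildhauer, A priori gradient estimates for bounded generalized solutions of a class of variational problems with linear growth. J. Convex Anal. 9 (2002), 117--137.
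\bibitem{BuGu} D.~L.~Burkholder, R.~F.~Gundy, Extrapolation and interpolation of quasi-linear operators on martingales. Acta Math. 124 (1970), 249--304.
\bibitem{CCS} F.~Cagnetti, A.~Chambolle, L.~Scardia, Korn and Poincar\'e--Korn inequalities for functions with a small jump set. Math. Ann. 383 (2022), 1179--1216.
\bibitem{CCF} A.~Chambolle, S.~Conti, G.~Francfort, Korn--Poincar\'e inequalities for functions with a small jump set. Indiana Univ. Math. J. 65 (2016), 1373--1399.
\bibitem{CKN} J.~Cheeger, B.~Kleiner, A.~Naor, Compression bounds for Lipschitz maps from the Heisenberg group to $L_{1}$. Acta Math. 207 (2011), 291--373.
\bibitem{DF} C.~De Filippis, Necessity of Ladyzhenskaya \& Ural'tseva's sufficient conditions in nonuniform ellipticity. arXiv:2608.30898.
\bibitem{EL} F.~Eitler, P.~Lewintan, On $\mathrm{BV}^{\mathbb{A}}$-minimisers in two dimensions. arXiv:2508.10508.
\bibitem{Federer} H.~Federer, \emph{Geometric measure theory}. Springer, 1969.
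\bibitem{Gm20} F.~Gmeineder, Regularity for the Dirichlet problem on BD. arXiv:1804.11123, whose numbering we follow. Published as: The regularity of minima for the Dirichlet problem on BD. Arch. Ration. Mech. Anal. 237 (2020), 1099--1171.
\bibitem{Gm26} F.~Gmeineder, The sharp ellipticity threshold for $\mathrm{W}^{1,1}$-regularity. arXiv:2609.29826.
\bibitem{GK} F.~Gmeineder, J.~Kristensen, Sobolev regularity for convex functionals on BD. Calc. Var. Partial Differential Equations 58 (2019), Paper No.~56.
\bibitem{Gustin} W.~Gustin, Boxing inequalities. J. Math. Mech. 9 (1960), 229--239.
\bibitem{Hedberg} L.~I.~Hedberg, On certain convolution inequalities. Proc. Amer. Math. Soc. 36 (1972), 505--510.
\bibitem{Ornstein} D.~Ornstein, A non-inequality for differential operators in the $L_{1}$ norm. Arch. Ration. Mech. Anal. 11 (1962), 40--49.
\bibitem{Temam} R.~Temam, \emph{Mathematical problems in plasticity}. Gauthier-Villars, 1985.
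\end{thebibliography}

\end{document}
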